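\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{A sharp H\"older threshold for quasi-linear stochastic strongly damped wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equations of Kelvin--Voigt viscoelasticity on the $d$-dimensional torus, forced by additive Gaussian noise, with a non-monotone stress that is only $\beta$-H\"older continuous in the strain. The irregular term has the same order as the linear part, and without noise uniqueness can fail for every $\beta<1$. For the covariance $Q=(-\Delta)^{-\varrho}$ with $|\varrho-d/2|<1$, put $\beta_*=(2+2\varrho-d)/(4+2\varrho-d)$. If $\beta>\beta_*$, we prove strong existence, pathwise uniqueness and almost Lipschitz dependence on the data and the stress, in every dimension and without any smallness condition. If $Q$ is not of trace class, the exponent is sharp for systems with enough components, including planar bodies. For each $\beta<\beta_*$ we construct a bounded, time-dependent, $\beta$-H\"older stress for which no solution exists, whatever the initial data and the stochastic basis. For a vector-valued string driven by space-time white noise, the threshold is $1/3$.

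\medskip
\noindent\textbf{Key words.} strongly damped wave equation, Kelvin--Voigt viscoelasticity, regularization by noise, pathwise uniqueness, non-existence
\end{abstract}

\section{Introduction}

We investigate a quasi-linear system of strongly damped wave equations with additive noise,
\begin{equation}\label{eq:main}
\left\{\begin{array}{ll}
\dd u_t=\Delta u_t\,\dd t+\Div S(t,x,\nabla u)\,\dd t+\dd W(t), & \text{in }\T^d\times(0,T],\\
u(\cdot,0)=u_0,\quad u_t(\cdot,0)=v_0, & \text{in }\T^d.
\end{array}\right.
\end{equation}
Here $\T^d=(\R/2\pi\mathbb Z)^d$, the displacement $u$ takes values in $\R^n$, and $W$ is a spatially homogeneous $Q$-Wiener process, possibly cylindrical. The strain $\nabla u$ and the elastic stress $S$ take values in $\M=\R^{n\times d}$. We ask how regular $S$ must be, as a function of the strain, for \eqref{eq:main} to be well-posed.

Without noise, \eqref{eq:main} is the Kelvin--Voigt model, which is used with non-monotone stresses to describe phase transitions in solids \cite{AnB,Pego,Ry,FD,KLST}. Its uniqueness theory rests on Lipschitz or one-sided Lipschitz bounds for $S$. A H\"older bound is not enough, as a simple example in section \ref{sec:ex} shows. For ordinary differential equations, additive noise removes this defect \cite{Zv,Ve}, and much work has gone into extending that fact to partial differential equations. Parabolic equations with drifts of order zero are treated, for instance, in \cite{DFPR,ABGS}. Drifts in differential form are singled out as a main open problem of the subject in \cite{ABOS}. That paper proves pathwise uniqueness for parabolic equations whose drift has strictly lower order than the linear part; see also \cite{Sharp}. For second order equations, the results of \cite{MP,AMP,AB} concern semi-linear problems, either undamped or with damping $(-\Delta)^\alpha u_t$, $\alpha<1$, in the case of the wave equation.

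As far as we know, it has remained open whether additive noise restores well-posedness of a wave equation whose principal part is irregular. Two obstacles arise in \eqref{eq:main}. The nonlinearity contains as many space derivatives as the damping. Moreover, the linear flow does not smooth the strain, so neither the null controllability used in \cite{AMP,AB} nor the compactness behind the usual construction of martingale solutions is available. Thus existence is in question as well as uniqueness.

We answer this question and locate the threshold. Let $Q=(-\Delta)^{-\varrho}$ with $\frac d2-1<\varrho<\frac d2+1$, and set
\begin{equation}\label{eq:threshold}
H=1+\frac\varrho2-\frac d4,\qquad \beta_*=1-\frac1{2H}=\frac{2+2\varrho-d}{4+2\varrho-d}.
\end{equation}
Suppose that $S$ is the sum of a Lipschitz function and a $\beta$-H\"older function of the strain, with $\beta>\beta_*$. Our first result (Theorem \ref{thm:wp}) states that \eqref{eq:main} has a pathwise unique strong solution. If the data and the stresses of two problems differ by $\varepsilon\le1$, then
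\begin{equation}\label{eq:intro-stab}
\sup_{t\in[0,T]}\|\nabla u(t)-\nabla u'(t)\|_{L^2(\Omega\times\T^d)}\le C\varepsilon\exp\big(C|\log\varepsilon|^\kappa\big)
\end{equation}
for some $\kappa<1$. Since $\beta_*\to0$ as $\varrho\to\frac d2-1$, every positive H\"older exponent is admissible for a suitable noise. For $\beta>\frac23$, finitely many Brownian motions suffice.

Our second result (Theorem \ref{thm:ne}) shows that $\beta_*$ cannot be lowered when $Q$ is not of trace class, that is, when $\varrho<\frac d2$. It requires $n\ge d$ for even $d$ and $n\ge d+1$ for odd $d$. For every $\beta<\beta_*$ there is a bounded continuous stress $S(t,F)$, uniformly $\beta$-H\"older in $F$, for which \eqref{eq:main} has no solution, not even in the probabilistically weak sense. This has no finite-dimensional counterpart, because there a bounded continuous drift always admits a weak solution.

Both proofs use the strong damping to write an equation for the strain with a nonlocal operator of order zero, as in \cite{Pego,Ry}. At a fixed point of the torus, the noise in this equation has conditional variance of order $h^{2H}$ over a time $h$. Accordingly, $1-\frac1{2H}$ is the exponent found in \cite{CG,Ge} for ordinary differential equations with fractional noise. Our averaging estimate is a form of stochastic sewing \cite{Le}, with the conditional expectations used in \cite{Ge,GG}. Those arguments need an $L^\infty$ bound for the conditional oscillation of the drift part, and the singular integrals in the strain equation do not preserve $L^\infty$. We prove instead an $L^q$ bound that is linear in $q$ on time intervals depending on $q$ (Lemma \ref{lem:osc}). We then optimize over $q$, as in Yudovich's theorem \cite{Yu}.

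The counterexample amplifies a small separation through a cascade of scales, by central limit fluctuations of an oscillating drift. Hess-Childs and Rowan \cite{HR} used such a mechanism, with random velocity fields, to disprove pathwise uniqueness in finite dimensions. Here the stress is explicit and the random phases come from the noise. We apply the amplification to the values of one solution at two nearby points, and contradict the continuity of translations in $L^2$.

The paper is arranged in four further sections. Section \ref{sec:setting} contains the assumptions, the well-posedness theorem and the facts about the linear problem. Section \ref{sec:wp} establishes the averaging estimates and proves that theorem. Non-existence is proved in section \ref{sec:ne}, and section \ref{sec:ex} gives examples.

\section{The quasi-linear stochastic strongly damped wave equation}\label{sec:setting}

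We give $\T^d$ its normalized Lebesgue measure. The spatial mean of $u$ does not affect $\nabla u$, so we take $u$, the data and the noise to have mean zero. Let $A=-\Delta$ on mean-zero functions, and let $\dot H^s$ be the associated Sobolev scale, with norm $|v|_s=\|A^{s/2}v\|_{L^2(\T^d)}$. The scalar product in $\M$ is written $E:F$. The process $W$ is a $Q$-Wiener process with respect to a normal filtration $\{\mathcal F_t\}$ on $(\Omega,\mathcal F,\mathbb P)$. This filtration may be larger than the one generated by $W$.

\begin{assumption}[Stress]\label{ass:S}
The map $S:[0,T]\times\T^d\times\M\to\M$ is Borel measurable. There are $\beta\in(0,1)$ and $M<\infty$ such that, for all $t,x,F,F'$,
\[
|S(t,x,0)|\le M,\qquad |S(t,x,F)-S(t,x,F')|\le M\big(|F-F'|^\beta+|F-F'|\big).
\]
\end{assumption}

\begin{assumption}[Noise]\label{ass:Q}
The operator $Q$ acts on each component as a Fourier multiplier with symbol $\mu_k=\mu_{-k}\ge0$, $k\in\mathbb Z^d\setminus\{0\}$. One of the following holds.
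\begin{itemize}
\item[(a)] $Q=A^{-\varrho}$ with $\frac d2-1<\varrho<\frac d2+1$. Then $H\in(\frac12,\frac32)$ is given by \eqref{eq:threshold}.
\item[(b)] $\sum_k\mu_k|k|^2<\infty$, and $\mu_k>0$ whenever $|k|=1$. Then we put $H=\frac32$.
\end{itemize}
\end{assumption}

\begin{assumption}[Initial data]\label{ass:data}
The data $u_0\in\dot H^1$ and $v_0\in\dot H^{-1}$ are deterministic.
\end{assumption}

Put $G(t)=A^{-1}(I-e^{-tA})$. A \emph{solution} of \eqref{eq:main} is an adapted process $u$ with continuous paths in $\dot H^1$ such that, almost surely, for all $t\in[0,T]$,
\begin{equation}\label{eq:mild}
u(t)=u_0+G(t)v_0+\int_0^tG(t-r)\Div S(r,\cdot,\nabla u(r))\,\dd r+\int_0^tG(t-r)\,\dd W(r).
\end{equation}
This is \eqref{eq:main} solved for each Fourier mode by variation of constants.

\begin{theorem}\label{thm:wp}
Let Assumptions \ref{ass:S}--\ref{ass:data} hold with $\beta>1-\frac1{2H}$, and put
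\[
\gamma=1-H(1-\beta)\in(\tfrac12,1),\qquad \kappa=\tfrac1\gamma-1\in(0,1).
\]
Then \eqref{eq:main} has a solution adapted to the augmented filtration of $W$, and any two solutions are indistinguishable. Let $u'$ be the solution with the same noise, with data $(u_0',v_0')$, and with a stress $S'$ that satisfies Assumption \ref{ass:S} with the same constants. If $\varepsilon\in(0,1]$ and
\begin{equation}\label{eq:eps}
|u_0-u_0'|_1+|v_0-v_0'|_{-1}+\sup|S-S'|\le\varepsilon,
\end{equation}
then \eqref{eq:intro-stab} holds, with $C$ depending only on $d,n,Q,\beta,M$ and $T$.
\end{theorem}

\begin{remark}
Assumption \ref{ass:Q} implies that $A^{-1/2}Q^{1/2}$ is Hilbert--Schmidt. This is the condition under which the semi-linear strongly damped equation is solved in $\dot H^1\times\dot H^{-1}$ in \cite{QW}, and we use the same gain of two derivatives. In case (a) the condition is equivalent to $\varrho>\frac d2-1$. For smaller $\varrho$, the strain of the linear problem is not in $L^2$.
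\end{remark}

To prepare the proofs we pass to the strain $F=\nabla u$. We omit the argument $x$ of $S$ from now on. Let $\Pi=-\nabla A^{-1}\Div$. This is the orthogonal projection of $L^2(\T^d;\M)$ onto gradients, and
\[
\widehat{\Pi X}(k)=\widehat X(k)k\otimes k/|k|^2,\qquad k\ne0.
\]
Then \eqref{eq:mild} is equivalent to
\begin{equation}\label{eq:strain}
F(t)=\phi(t)+Z(t),\qquad \phi(t)=Y(t)+\int_0^tK(t-r)S(r,F(r))\,\dd r,
\end{equation}
where
\[
Y(t)=\nabla u_0+\nabla G(t)v_0,\qquad K(t)=-\Pi(I-e^{t\Delta}),\qquad Z(t)=\nabla\int_0^tG(t-r)\,\dd W(r).
\]
The process $\nabla A^{-1}W$ is a Wiener process of trace class in $L^2(\T^d;\M)$. Hence $Z\in L^2(\Omega;C([0,T];L^2))$, see \cite{DZ}. Since $K(t)$ is a contraction on $L^2$ and $S$ grows at most linearly, Gronwall's inequality places the strain of every solution in the same space.

We regard random fields as random variables on the probability space $\Omega\times\T^d$, with measure $\PP=\mathbb P\otimes\dd x$ and filtration $\G_t=\mathcal F_t\otimes\mathcal B(\T^d)$. We write $\E$ for the expectation, $\|\cdot\|_q$ for the norm of $L^q(\PP)$, and
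\[
\|\cdot\|=\|\cdot\|_2,\qquad \E_a=\E(\,\cdot\,|\,\G_a),\qquad \langle X\rangle_a=(\E_a|X|^2)^{1/2}.
\]
The operator $\E_a$ is also the conditional expectation given $\mathcal F_a$ of $L^2(\T^d)$-valued random variables. It therefore commutes with $K(t)$ and with translations. The letters $c,C$ denote positive constants that may change between occurrences. They never depend on the exponent $q$.

\begin{lemma}\label{lem:K}
(i) For $q\ge2$, $t\ge0$, $a\in[0,T]$ and $X\in L^2(\PP;\M)$,
\begin{equation}\label{eq:Kq}
\|\langle K(t)X\rangle_a\|_q\le Cq\,\|\langle X\rangle_a\|_q.
\end{equation}
(ii) Let $a<b\le t$, $\gamma\in(\frac12,1)$ and $g\in L^\infty(a,b;L^2(\PP;\M))$. If $\|\int_r^bg\,\dd\sigma\|\le N(b-r)^\gamma$ for all $r\in[a,b]$, then
\begin{equation}\label{eq:Kint}
\Big\|\int_a^bK(t-r)g(r)\,\dd r\Big\|\le3N(b-a)^\gamma.
\end{equation}
\end{lemma}
{\it Proof of Lemma \ref{lem:K}.}
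The entries of $\Pi$ are second order Riesz transforms, whose norms on $L^q(\T^d)$ are at most $Cq$. The heat semigroup is contractive on $L^q(\T^d)$. By the Marcinkiewicz--Zygmund theorem, $K(t)$ thus has norm at most $Cq$ also on functions with values in any Hilbert space; see \cite{Gr} for these facts.

Let $\lambda_\omega$ be a regular conditional law of the $L^2(\T^d;\M)$-valued variable $X$ given $\mathcal F_a$. For almost every $\omega$, the evaluation $(f,x)\mapsto f(x)$ defines a function of $x$ with values in $L^2(\lambda_\omega;\M)$. Its norm at $x$ is $\langle X\rangle_a(\omega,x)$, and the norm of its image under $K(t)$ is $\langle K(t)X\rangle_a(\omega,x)$. Applying the Hilbert-valued bound and integrating its $q$-th power in $\omega$ gives \eqref{eq:Kq}.

For (ii), put $I(r)=\int_r^bg\,\dd\sigma$. Integration by parts yields
\[
\int_a^bK(t-r)g(r)\,\dd r=K(t-a)I(a)-\int_a^bK'(t-r)I(r)\,\dd r.
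\]
On $L^2$, the norm of $K'(t-r)=\Pi\Delta e^{(t-r)\Delta}$ is at most $(t-r)^{-1}\le(b-r)^{-1}$. The right side therefore has norm at most $(1+1/\gamma)N(b-a)^\gamma$. $\square$

\begin{lemma}\label{lem:Z}
Let Assumption \ref{ass:Q} hold, and let $h=r-a\in(0,1]$. Under $\PP$, the variable $Z(r)-\E_aZ(r)$ is independent of $\G_a$ and centered Gaussian. Its covariance $\Gamma(h)$ satisfies
\begin{equation}\label{eq:Gamma}
c\,h^{2H}I\le\Gamma(h)\le C\,h^{2H}I.
\end{equation}
\end{lemma}
{\it Proof of Lemma \ref{lem:Z}.}
The field $Z(r)-\E_aZ(r)=\nabla\int_a^rG(r-\sigma)\,\dd W(\sigma)$ is independent of $\mathcal F_a$. At almost every $x$, its scalar product with $E\in\M$ is centered Gaussian with variance
\begin{equation}\label{eq:var}
\sum_{k\ne0}\mu_k\frac{|Ek|^2}{|k|^4}\int_0^h(1-e^{-\sigma|k|^2})^2\,\dd\sigma.
\end{equation}
This does not depend on $x$, which proves the independence of $\G_a$. The integral in \eqref{eq:var} is comparable to $\min(h,h^3|k|^4)$. In case (a), the symmetries of the lattice show that \eqref{eq:var} is comparable to
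\[
|E|^2\sum_{k\ne0}|k|^{2-d-4H}\min(h,h^3|k|^4).
\]
Splitting the sum at $|k|=h^{-1/2}$ gives \eqref{eq:Gamma}. In case (b), the modes $|k|=1$ give the lower bound $ch^3|E|^2$. The upper bound follows from $\sum\mu_k|k|^2<\infty$. $\square$

The same argument applies to the stochastic integral over any subinterval of $[a,r]$, and to differences of its translates. These are also Gaussian and independent of $\G_a$.

\section{Averaging estimates and well-posedness}\label{sec:wp}

Throughout this section the hypotheses of Theorem \ref{thm:wp} are in force. We shall often use the identities
\[
H(\beta-1)=\gamma-1,\qquad H(\beta-2)+1+H\beta=2\gamma-1.
\]

\subsection{Conditional oscillation of the drift part}

We first show that, over short times, $\phi$ is more predictable than $Z$.

\begin{lemma}\label{lem:osc}
There is $c_0\in(0,1]$ with the following property. If $F=\phi+Z$ is the strain of a solution, $q\ge2$, $0\le a<r\le T$ and $q(r-a)^\gamma\le c_0$, then
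\begin{equation}\label{eq:osc}
\|\langle\phi(r)-\E_a\phi(r)\rangle_a\|_q\le Cq\,(r-a)^{1+H\beta}.
\end{equation}
\end{lemma}
{\it Proof of Lemma \ref{lem:osc}.}
Put $h=r-a\le1$. For $\sigma\in[a,r]$ let
\[
V(\sigma)=\phi(\sigma)-\E_a\phi(\sigma),\qquad R(\sigma)=S(\sigma,F(\sigma))-\E_aS(\sigma,F(\sigma)).
\]
Equation \eqref{eq:strain} gives
\begin{equation}\label{eq:V}
V(t)=\int_a^tK(t-\sigma)R(\sigma)\,\dd\sigma,\qquad t\in[a,r].
\end{equation}
The conditional mean minimizes the conditional mean square distance. Together with Jensen's inequality, this shows that
\[
\langle R\rangle_a\le\langle S(\sigma,F)-S(\sigma,\E_aF)\rangle_a\le M\big(\langle F-\E_aF\rangle_a^\beta+\langle F-\E_aF\rangle_a\big).
\]
By Lemma \ref{lem:Z}, $\langle F-\E_aF\rangle_a\le Ch^H+\langle V\rangle_a$. Since $y^\beta\le h^{H\beta}+h^{\gamma-1}y$ for $y\ge0$, we obtain
\begin{equation}\label{eq:R}
\langle R(\sigma)\rangle_a\le Ch^{H\beta}+Ch^{\gamma-1}\langle V(\sigma)\rangle_a.
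\end{equation}

Next we check that $N=\sup_{\sigma\in[a,r]}\|\langle V(\sigma)\rangle_a\|_q$ is finite. Write $R=R_0+BV$, where $R_0=\mathbf 1_{\{\langle V\rangle_a\le1\}}R$ and $B=B(\sigma)$ is the linear operator
\[
BX=\mathbf 1_{\{\langle V\rangle_a>1\}}\,\frac{\E_a(X:V)}{\langle V\rangle_a^2}\,R.
\]
By \eqref{eq:R} and the conditional Cauchy--Schwarz inequality, $\langle R_0\rangle_a\le C_h$ and $\langle BX\rangle_a\le C_h\langle X\rangle_a$. Thus \eqref{eq:V} is a linear Volterra equation for $V$. Its unique solution in $L^\infty(a,r;L^2(\PP))$ is given by the Neumann series. By \eqref{eq:Kq}, this series also converges in the norm $\sup_\sigma\|\langle\cdot\rangle_a\|_q$. Hence $N<\infty$.

Finally, \eqref{eq:Kq}, \eqref{eq:V} and \eqref{eq:R} give $N\le Cqh^{1+H\beta}+Cqh^\gamma N$. The last term can be absorbed when $c_0$ is small. $\square$

\subsection{Time integrals of the difference of two stresses}

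Let $F=\phi+Z$ and $F'=\phi'+Z$ be the strains of two solutions with the same noise, and with stresses $S$ and $S'$. Define
\begin{equation}\label{eq:delta}
\delta=F-F'=\phi-\phi',\qquad X(r)=S(r,F(r))-S(r,F'(r)).
\end{equation}
At a fixed time, $X$ is only of size $|\delta|^\beta$. Its time integral is almost linear in $\delta$.

\begin{lemma}\label{lem:avg}
Let $q>2$, and let $[s,t]\subset[0,T]$ have length $\ell$ with $q\ell^\gamma\le c_0$. Put
\[
D=\sup_{r\in[s,t]}\|\delta(r)\|,\qquad B=\sup_{s\le a<r\le t}\frac{\|\delta(r)-\E_a\delta(r)\|}{(r-a)^\gamma}.
\]
Then
\begin{equation}\label{eq:avg}
\Big\|\int_s^tX(r)\,\dd r\Big\|\le C\ell^\gamma\big(D+e^{-q}+\ell^\gamma B\big).
\end{equation}
\end{lemma}
{\it Proof of Lemma \ref{lem:avg}.}
For $s\le a<r\le t$, let $S_{a,r}$ be the convolution of $S(r,\cdot)$ with the centered Gaussian density on $\M$ of covariance $\Gamma(r-a)$. The derivatives of that density have integral zero. So Assumption \ref{ass:S} and \eqref{eq:Gamma} give
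\begin{equation}\label{eq:smooth}
|S_{a,r}-S(r,\cdot)|\le C(r-a)^{H\beta},\qquad |\nabla_F^iS_{a,r}|\le C(r-a)^{H(\beta-i)},\quad i=1,2.
\end{equation}
Set $X^a(r)=S_{a,r}(\E_aF(r))-S_{a,r}(\E_aF'(r))$. This variable is $\G_a$-measurable, and
\begin{equation}\label{eq:Xa}
\|X^a(r)\|\le C(r-a)^{\gamma-1}D.
\end{equation}
By Lemma \ref{lem:Z}, Lemma \ref{lem:osc} and \eqref{eq:smooth}, $\|X^a(r)-X(r)\|\to0$ uniformly as $r-a\to0$. With $h_j=2^{-j}\ell$ and $a_j=a_j(r)=\max(s,r-h_j)$, it follows that
\begin{equation}\label{eq:tel}
\int_s^tX(r)\,\dd r=\int_s^tX^s(r)\,\dd r+\sum_{j\ge0}\int_s^tV_j(r)\,\dd r,\qquad V_j=X^{a_{j+1}}-X^{a_j}.
\end{equation}
By \eqref{eq:Xa}, the first term on the right has norm at most $C\ell^\gamma D$.

We have $V_j(r)=0$ if $r-s\le h_j/2$. Otherwise both $r-a_j$ and $r-a_{j+1}$ lie in $[h_j/2,h_j]$, so $\|V_j(r)\|\le Ch_j^{\gamma-1}D$. The centered variable $V_j(r)-\E_{a_j}V_j(r)$ is $\G_r$-measurable. Its values at times more than $h_j$ apart are therefore orthogonal. Since $\gamma>\frac12$,
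\begin{equation}\label{eq:mart}
\sum_{j\ge0}\Big\|\int_s^t(V_j-\E_{a_j}V_j)\,\dd r\Big\|\le C\sum_{j\ge0}(\ell h_j)^{1/2}h_j^{\gamma-1}D\le C\ell^\gamma D.
\end{equation}

It remains to bound the conditional means. Fix $j$ and $r>s+h_j/2$. Abbreviate $h=h_j$, $a=a_j$, $b=a_{j+1}$ and $f=S_{b,r}$, and put
\[
\zeta=\E_bZ(r)-\E_aZ(r),\qquad P=\E_aF(r)+\zeta,\qquad \eta=\E_b\phi(r)-\E_a\phi(r).
\]
Define $P'$ and $\eta'$ in the same way from $F'$ and $\phi'$. The variable $\zeta$ is Gaussian and independent of $\G_a$, with covariance $\Gamma(r-a)-\Gamma(r-b)$. Hence $X^a(r)=\E_a[f(P)-f(P')]$. Since $\E_bF(r)=P+\eta$, we find
\[
\E_aV_j(r)=\E_a\big[f(P+\eta)-f(P)-f(P'+\eta)+f(P')\big]+\E_a\big[f(P'+\eta)-f(P'+\eta')\big]=:J_1+J_2.
\]
We have $\eta-\eta'=\E_b(\delta(r)-\E_a\delta(r))$. Thus \eqref{eq:smooth} gives $\|J_2\|\le Ch^{2\gamma-1}B$.

For $J_1$ we note that $P-P'=\E_a\delta(r)$ is $\G_a$-measurable. By \eqref{eq:smooth},
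\[
|\nabla f(\xi)-\nabla f(\xi')|\le Ch^{H(\beta-2)}\min(|\xi-\xi'|,1).
\]
Consequently
\[
|J_1|\le Ch^{H(\beta-2)}\min(|\E_a\delta(r)|,1)\,\langle\phi(r)-\E_a\phi(r)\rangle_a.
\]
The norm of $\min(|\E_a\delta(r)|,1)$ in $L^{2q/(q-2)}(\PP)$ is at most $D^{1-2/q}$. H\"older's inequality and Lemma \ref{lem:osc} now give $\|J_1\|\le Cqh^{2\gamma-1}D^{1-2/q}$. Summing over $j$, we arrive at
\begin{equation}\label{eq:pred}
\sum_{j\ge0}\int_s^t\|\E_{a_j}V_j(r)\|\,\dd r\le C\ell^{2\gamma}\big(qD^{1-2/q}+B\big).
\end{equation}
Considering $D\ge e^{-q}$ and $D<e^{-q}$ separately shows that $D^{1-2/q}\le e^2(D+e^{-q})$. Since $q\ell^\gamma\le1$, the claim follows from \eqref{eq:tel}--\eqref{eq:pred}. $\square$

\medskip
{\it Proof of Theorem \ref{thm:wp}.}
We begin with stability and uniqueness. Take any two solutions as in \eqref{eq:delta} that satisfy \eqref{eq:eps}, now allowing $\varepsilon=0$. Then
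\begin{equation}\label{eq:deltaeq}
\delta(t)=Y(t)-Y'(t)+\int_0^tK(t-r)\big(X(r)+\mathcal E(r)\big)\,\dd r,
\end{equation}
where $\mathcal E=S(\cdot,F')-S'(\cdot,F')$. Both $\|Y(t)-Y'(t)\|$ and $\|\mathcal E(r)\|$ are at most $\varepsilon$.

Let $q>2$ and $\ell=(c_0/q)^{1/\gamma}$. Divide $[0,T]$ into at most $Cq^{1/\gamma}$ intervals $I_i=[t_{i-1},t_i]$ of length at most $\ell$, and put
\[
D_i=\sup_{r\le t_i}\|\delta(r)\|,\qquad N_i=\sup_{[s,t]\subset I_i,\ s<t}(t-s)^{-\gamma}\Big\|\int_s^tX(r)\,\dd r\Big\|<\infty.
\]
For $a<r$ in $I_i$, only the integral over $[a,r]$ in \eqref{eq:deltaeq} contributes to $\delta(r)-\E_a\delta(r)$. Hence \eqref{eq:Kint} gives
\[
\|\delta(r)-\E_a\delta(r)\|\le(3N_i+\varepsilon)(r-a)^\gamma.
\]
Lemma \ref{lem:avg} then yields $N_i\le C(D_i+e^{-q}+\varepsilon)+Cq^{-1}N_i$. For $q$ at least some fixed $q_0$, the last term can be absorbed.

Now split the integral in \eqref{eq:deltaeq} along the partition and apply \eqref{eq:Kint} to each piece. This gives
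\[
D_m\le C\varepsilon+3\ell^\gamma\sum_{i\le m}N_i\le C\varepsilon+\frac Cq\sum_{i\le m}\big(D_i+e^{-q}+\varepsilon\big).
\]
After enlarging $q_0$ to absorb the term $i=m$, the discrete Gronwall inequality implies
\begin{equation}\label{eq:final}
\sup_{t\le T}\|\delta(t)\|\le C(\varepsilon+e^{-q})\exp(Cq^\kappa),\qquad q\ge q_0.
\end{equation}
If $\varepsilon>0$, the choice $q=\max(q_0,|\log\varepsilon|)$ proves \eqref{eq:intro-stab}. If $\varepsilon=0$, we let $q\to\infty$ and use $\kappa<1$ to get $\delta=0$. By continuity of the paths, the two solutions are indistinguishable.

For existence, let $S_j$ be the mollification of $S$ in the strain variable at scale $2^{-j}$. It satisfies Assumption \ref{ass:S} with constant $3M$. It is Lipschitz in the strain, uniformly in $(t,x)$, and $\sup|S_j-S|\le2M2^{-j\beta}$. Picard iteration in \eqref{eq:strain} gives a solution $F_j$ for $S_j$, adapted to the filtration of $W$. By \eqref{eq:intro-stab}, the $F_j$ converge in $C([0,T];L^2(\PP))$ to a limit $F$, which has a progressively measurable version. Then $S_j(\cdot,F_j)\to S(\cdot,F)$ in $L^2(\PP)$, uniformly in time.

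Define $u$ by the right side of \eqref{eq:mild}, with $F(r)$ in place of $\nabla u(r)$. This process is adapted and has continuous paths in $\dot H^1$. Passing to the limit in \eqref{eq:strain} shows that $\nabla u(t)=F(t)$ almost surely for each $t$. Hence $u$ is a solution. $\square$

\section{Non-existence below the threshold}\label{sec:ne}

In this section $Q=A^{-\varrho}$ with $\frac d2-1<\varrho<\frac d2$, so that $\frac12<H<1$.

\begin{theorem}\label{thm:ne}
Suppose that $n\ge d$ if $d$ is even, and $n\ge d+1$ if $d$ is odd. For every $\beta\in(0,\beta_*)$ there is a bounded continuous map $S:[0,\infty)\times\M\to\M$, smooth for $t>0$ and $\beta$-H\"older in $F$ uniformly in $t$, with the following property. For all $T>0$ and all $(u_0,v_0)\in\dot H^1\times\dot H^{-1}$, problem \eqref{eq:main} has no solution on any stochastic basis.
\end{theorem}

\begin{remark}
This stress does not depend on $x$, so $u=0$ solves the equation without noise. Below the threshold, the noise can therefore destroy existence.
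\end{remark}

\begin{remark}
Sharpness refers to the class of stresses in Assumption \ref{ass:S}. Our example depends on time and is not the gradient of an energy. We do not decide the case $\beta=\beta_*$. Nor do we claim that Theorem \ref{thm:wp} is optimal for noise of trace class, or for the remaining pairs $(n,d)$, such as $n=d=3$.
\end{remark}

\subsection{Construction of the stress}

Let $d'\le n$ be the smallest even integer with $d'\ge d$. Let $E_0\in\M$ be the matrix of the inclusion $\R^d\subset\R^{d'}\subset\R^n$. Put $E_1=JE_0$, where $J$ is an orthogonal skew-symmetric map of $\R^{d'}$, and extend the notation by $E_{j+2}=E_j$ for $j\in\mathbb Z$. Then $|E_jk|=|k|$ and $E_0k\cdot E_1k=0$ for all $k\in\R^d$. The formula for $\Pi$ shows that, for scalar functions $g$,
\begin{equation}\label{eq:shear}
E_j:K(t)(gE_j)=-(I-e^{t\Delta})g,\qquad E_j:K(t)(gE_{j-1})=0.
\end{equation}

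Since $\beta+\frac1{2H}<1$ and $H<1$, we can fix $\nu\in(0,\frac1{10}]$ such that
\begin{equation}\label{eq:nu}
\theta:=\beta+\frac1{2H}+\Big(\frac3{2H}+\frac52\Big)\nu\le1-2\nu,\qquad (2H-1)(1+2\nu)\le1-\nu,\qquad \nu\le\frac1H-1.
\end{equation}
For a large number $\lambda_0$ and $j\ge0$, put $\lambda_j=\lambda_0^{\theta^{-j}}$, so that $\lambda_{j-1}=\lambda_j^\theta$. Set
\[
t_j=\lambda_j^{-\nu},\qquad \tau_j=\lambda_j^{-4\nu},\qquad h_j=\lambda_j^{-(1-\nu)/H},\qquad w_j=\lambda_j^{-(1+\nu)/H},\qquad N_j=\lfloor\tau_j/h_j\rfloor.
\]
We call $I_j=[t_j,t_j+2\tau_j]$ the $j$-th stage. Stages with larger index come earlier. We take $\lambda_0$ so large that, for all $j$,
\[
I_j\subset(0,1],\qquad I_{j+1}\subset(0,t_j/2],\qquad 2w_j\le h_j,\qquad N_j\ge\tfrac12\lambda_j^{1/2}\ge1.
\]
The definition of $\theta$ gives
\begin{equation}\label{eq:Lambda}
\Lambda_j:=\lambda_j^{\theta-\beta}w_j\sqrt{N_j}\in\big[\tfrac12\lambda_j^{\nu/2},\,\lambda_j^{\nu/2}\big].
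\end{equation}

Choose $\chi\in C_c^\infty(0,1)$ with $0\le\chi\le2$ and $\int\chi=1$. During stage $j$, the stress consists of $N_j$ pulses of width $w_j$ and spacing $h_j$:
\begin{equation}\label{eq:S}
S(t,F)=\sum_{j\ge0}\lambda_j^{-\beta}\chi_j(t)\cos(\lambda_jE_j:F)\,E_{j-1},\qquad
\chi_j(t)=\sum_{m=1}^{N_j}\chi\Big(\frac{t-t_j-mh_j}{w_j}\Big).
\end{equation}
The pulses have disjoint supports, and $\chi_j$ is supported in $I_j$. Moreover $\lambda_j^{-\beta}\to0$ and $\lambda^{-\beta}|\cos\lambda a-\cos\lambda b|\le2|a-b|^\beta$. Hence $S$ has the regularity stated in Theorem \ref{thm:ne}.

By \eqref{eq:shear}, the stress in stage $j$ does not alter the component $E_j:F$ on which it depends. It alters the component on which the next stage depends.

\subsection{Growth of spatial differences}

Write $D_yg(x)=g(x+ye_1)-g(x)$ for $y>0$. We need some further bounds for the noise.

\begin{lemma}\label{lem:z}
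Let $z=E_j:Z$, $0\le a<r\le1$, $h=r-a$ and $0<y\le1$. Then
\begin{align}
\|z(r)-z(a)\|^2&\le Ch^{2H},\label{eq:z1}\\
\|D_yz(r)-D_yz(a)\|^2&\le Cy^{4H-2}h,\label{eq:z2}\\
\|D_yz(r)-\E_aD_yz(r)\|^2&\ge cy^{4H-2}h\qquad\text{if }y^2\le h.\label{eq:z3}
\end{align}
\end{lemma}
{\it Proof of Lemma \ref{lem:z}.}
By It\^o's isometry, the mode $k$ contributes to $\|z(r)-z(a)\|^2$ the amount
\[
|k|^{2-d-4H}\Big(\int_0^h(1-e^{-\sigma|k|^2})^2\,\dd\sigma+(1-e^{-h|k|^2})^2\int_0^ae^{-2\sigma|k|^2}\,\dd\sigma\Big).
\]
This is at most $C|k|^{2-d-4H}\min(h,h^2|k|^2)$. Splitting the sum at $|k|=h^{-1/2}$ and using $\frac12<H<1$ gives \eqref{eq:z1}.

The operator $D_y$ multiplies each contribution by $|e^{\ii k_1y}-1|^2\le\min(4,|k|^2y^2)$. Bounding $\min(h,h^2|k|^2)$ by $h$ and splitting at $|k|=1/y$ gives \eqref{eq:z2}.

In \eqref{eq:z3} only the first integral occurs. We keep the modes with $1/y\le k_1\le3/y$ and $|k_i|\le1/y$ for $i\ge2$. There are at least $cy^{-d}$ of them. Since $h|k|^2\ge1$, each contributes at least $cy^{d+4H-2}h$. $\square$

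\medskip
{\it Proof of Theorem \ref{thm:ne}.}
Suppose that $F$ is the strain of a solution on $[0,T]$ for the stress \eqref{eq:S}. We consider only indices $j\ge j_0$, where $j_0$ is large and $I_{j_0}\subset(0,T]$. Constants may depend on the initial data, but not on $j$ or on the index $L$ introduced below. Put
\[
f_j=E_j:F,\qquad z_j=E_j:Z,\qquad g_j(r)=\lambda_j^{-\beta}\chi_j(r)\cos(\lambda_jf_j(r)).
\]
By \eqref{eq:strain} and \eqref{eq:shear},
\begin{equation}\label{eq:dec}
f_j(r)=z_j(r)+P_j+R_j(r),\qquad r\in I_j,
\end{equation}
where, with sums over $i=j+1,j+3,\dots$,
\begin{align*}
P_j&=E_j:\nabla(u_0+A^{-1}v_0)-\sum_i\int_{I_i}g_i(\sigma)\,\dd\sigma,\\
R_j(r)&=-e^{r\Delta}\big(E_j:\nabla A^{-1}v_0\big)+\sum_i\int_{I_i}e^{(r-\sigma)\Delta}g_i(\sigma)\,\dd\sigma.
\end{align*}
Both $P_j$ and $R_j(r)$ are $\G_{t_j/2}$-measurable. In the formula for $R_j$ we have $r-\sigma\ge t_j/2$ and $|g_i|\le2$. Hence
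\begin{equation}\label{eq:Rj}
\|\partial_rR_j(r)\|+\|\nabla R_j(r)\|\le C\lambda_j^\nu,\qquad r\in I_j.
\end{equation}

Fix $L\ge j_0$ and define $y=y_L$ by $y^{2H-1}=\lambda_L^{-1+\nu}$. By \eqref{eq:nu}, $y\le\lambda_L^{-1-2\nu}$. For $j\le L$ set
\[
\Theta_j=\lambda_jD_yf_j(t_j),\qquad p_j=\PP\big(|e^{\ii\Theta_j}-1|\le\lambda_j^{-\nu/4}\big).
\]
Thus $p_j$ is the probability that the phases at $x$ and $x+ye_1$ nearly agree at the start of stage $j$. We show that $p_j$ is small, uniformly in $L$.

\smallskip
\emph{Step 1: two approximations.}
Let $j\le L$. By \eqref{eq:z2}, \eqref{eq:dec} and \eqref{eq:Rj},
\begin{equation}\label{eq:frozen}
\sup_{r\in I_j}\|\lambda_jD_yf_j(r)-\Theta_j\|\le C\lambda_j\big(y^{2H-1}\tau_j^{1/2}+y\lambda_j^\nu\big)\le C\lambda_j^{-\nu}.
\end{equation}
If also $j>j_0$, then \eqref{eq:z2} with $a=0$ gives in the same way
\begin{equation}\label{eq:ThetaP}
\|\Theta_{j-1}-\lambda_{j-1}D_yP_{j-1}\|\le C\lambda_j^\theta\big(y^{2H-1}+y\lambda_j^\nu\big)\le C\lambda_j^{\theta-1+\nu}\le C\lambda_j^{-\nu}.
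\end{equation}

\smallskip
\emph{Step 2: the noise separates the phases at stage $L$.}
By \eqref{eq:dec}, the variable $\Theta_L$ is Gaussian conditionally on $\G_{t_L/2}$. Since $y^2\le t_L/2$, estimate \eqref{eq:z3} bounds its variance from below by $c\lambda_L^2y^{4H-2}t_L=c\lambda_L^\nu$. Its conditional law modulo $2\pi$ therefore has a uniformly bounded density, and
\begin{equation}\label{eq:seed}
p_L\le C\lambda_L^{-\nu/4}.
\end{equation}

\smallskip
\emph{Step 3: the effect of one stage.}
Fix $j_0<j\le L$, and drop the index $j$ from $\lambda,h,w,N,\Lambda,f$ and $\Theta$. Put $r_m=t_j+mh$ and $U_m=\lambda f(r_m)$. Then $P_{j-1}=P_{j+1}-\int_{I_j}g_j\,\dd r$, and
\[
D_y\int_{I_j}g_j\,\dd r=\lambda^{-\beta}w\,\operatorname{Re}\sum_{m=1}^N\xi_m,\qquad
\xi_m=\frac1w\int\chi\Big(\frac{r-r_m}w\Big)e^{\ii\lambda f(r)}\big(e^{\ii\lambda D_yf(r)}-1\big)\,\dd r.
\]
We compare $\xi_m$ with $\xi_m^0=e^{\ii U_m}(e^{\ii\Theta}-1)$. By \eqref{eq:z1}, \eqref{eq:Rj}, \eqref{eq:frozen} and the last condition in \eqref{eq:nu},
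\[
\|\xi_m-\xi_m^0\|\le C\big(\lambda w^H+\lambda^{1+\nu}w+\lambda^{-\nu}\big)\le C\lambda^{-\nu}.
\]

Let $b_m=r_m-h/2\ge t_j$. Since $2w\le h$, the variables $\xi_m$, $\xi_m^0$ and $U_m$ are $\G_{b_{m+1}}$-measurable. Now let $r\in[r_m,r_m+w]$. By \eqref{eq:dec} and Lemma \ref{lem:Z}, each of $\lambda f(r)$ and $\lambda f(r)+\lambda D_yf(r)$ is Gaussian conditionally on $\G_{b_m}$, with variance at least $c\lambda^2h^{2H}=c\lambda^{2\nu}$. As $\Theta$ is $\G_{t_j}$-measurable, this gives
\[
|\E_{b_m}(\xi_m-\xi_m^0)|\le4\exp(-c\lambda^{2\nu}).
\]
After these conditional means are subtracted, the variables $\xi_m-\xi_m^0$ are martingale differences. Therefore $\|\sum_m(\xi_m-\xi_m^0)\|\le C\sqrt N\lambda^{-\nu}$. Combining this with \eqref{eq:Lambda} and \eqref{eq:ThetaP}, we obtain
\begin{equation}\label{eq:Psi}
\|\Theta_{j-1}-\Psi\|\le C\lambda^{-\nu/2},\qquad
\Psi:=\lambda_{j-1}D_yP_{j+1}-\frac\Lambda{\sqrt N}\operatorname{Re}\Big[(e^{\ii\Theta}-1)\sum_{m=1}^Ne^{\ii U_m}\Big].
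\end{equation}

\smallskip
\emph{Step 4: the separation passes to the next stage.}
A Gaussian law of variance $v\ge1$, reduced modulo $2\pi$, is within $Ce^{-v/2}$ of the uniform law in total variation. This follows from its Fourier series. We apply it successively to $U_m$ given $\G_{b_m}$. Conditionally on $\G_{t_j}$, the law of $(U_1,\dots,U_N)$ modulo $2\pi$ is thus within $CN\exp(-c\lambda^{2\nu})$ of that of $N$ independent uniform variables.

For a uniform variable $U$ we have $\E e^{\ii t\cos U}=J_0(t)$, where $J_0$ is the Bessel function, and $|J_0(t)|\le\exp(-c\min(t^2,1))$. Both $\Theta$ and $P_{j+1}$ are $\G_{t_j}$-measurable. For every integer $l\ne0$ it follows that
\[
|\E_{t_j}e^{\ii l\Psi}|\le\exp\big(-c\min(\Lambda^2|e^{\ii\Theta}-1|^2,N)\big)+CN\exp(-c\lambda^{2\nu}).
\]
On the event $\mathcal A=\{|e^{\ii\Theta}-1|>\lambda^{-\nu/4}\}\in\G_{t_j}$, the right side is at most $C\exp(-c\lambda^{\nu/2})$, by \eqref{eq:Lambda}.

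Put $\eta=\lambda_{j-1}^{-\nu/4}$ and $l_0=\lfloor1/\eta\rfloor$. The Fej\'er kernel $\sum_{|l|<l_0}(1-|l|/l_0)e^{\ii l\psi}$ is nonnegative, and it is at least $4l_0/\pi^2$ where $|e^{\ii\psi}-1|\le2\eta$. Hence
\[
\PP\big(\mathcal A\cap\{|e^{\ii\Psi}-1|\le2\eta\}\big)\le C\eta+C\exp(-c\lambda^{\nu/2})\le C\eta.
\]
By \eqref{eq:Psi} and $\eta\ge\lambda^{-\nu/4}$, we also have $\PP(|\Theta_{j-1}-\Psi|>\eta)\le C\lambda^{-\nu}\eta^{-2}\le C\eta$. The complement of $\mathcal A$ has probability $p_j$. We conclude that
\begin{equation}\label{eq:step}
p_{j-1}\le p_j+C\lambda_{j-1}^{-\nu/4}.
\end{equation}

\smallskip
\emph{Step 5: conclusion.}
By \eqref{eq:seed} and \eqref{eq:step},
\[
p_j\le C\sum_{i\ge j}\lambda_i^{-\nu/4}\qquad\text{for all }L\ge j\ge j_0.
\]
Fix $j$ so large that the right side is at most $\frac12$, and let $L\to\infty$. Then $y_L\to0$. Since $f_j(t_j)\in L^2(\Omega\times\T^d)$ and translations are continuous on this space, $\Theta_j=\lambda_jD_{y_L}f_j(t_j)\to0$ in $L^2(\PP)$. Hence $p_j\to1$, which is a contradiction. $\square$

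\section{Examples}\label{sec:ex}

We first show that the noise is needed in Theorem \ref{thm:wp}. Let $n\ge2$ and $\beta\in(0,1)$, and consider the nonconvex energy $\frac12|F|^2-\frac1{1+\beta}|F|^{1+\beta}$. Its stress
\begin{equation}\label{eq:well}
S(F)=F-|F|^{\beta-1}F
\end{equation}
satisfies Assumption \ref{ass:S}. Without noise, $u=a(t)(\cos x_1,\sin x_1,0,\dots,0)$ with $a\ge0$ solves \eqref{eq:main} if $a''+a'+a=a^\beta$. For zero data this means
\[
a(t)=\int_0^tg(t-r)a(r)^\beta\,\dd r,\qquad g(\sigma)=\tfrac2{\sqrt3}\,e^{-\sigma/2}\sin\big(\tfrac{\sqrt3}2\sigma\big).
\]
On $[0,1]$ we have $\sigma/2\le g(\sigma)\le\sigma$. Thus $t^{2/(1-\beta)}$ is a supersolution, and $ct^{2/(1-\beta)}$ is a subsolution for small $c>0$. Monotone iteration gives a solution between them, in addition to $a=0$. So uniqueness fails for every $\beta<1$. With noise of covariance $A^{-\varrho}$ and $\varrho$ sufficiently close to $\frac d2-1$, the same problem is well-posed.

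Next, take $d=1$ and space-time white noise, which is the case $\varrho=0$. Then $H=\frac34$. Problem \eqref{eq:main} is well-posed for all stresses with $\beta>\frac13$. If $n\ge2$, it can have no solution for any given $\beta<\frac13$.

For a planar body, $n=d=2$, and $Q=A^{-\varrho}$ with $0<\varrho<1$, the two theorems identify the threshold as $\beta_*=\varrho/(1+\varrho)$.

Finally, suppose that only the modes $\cos x_i$ and $\sin x_i$, $1\le i\le d$, of each component are forced, by $2dn$ independent standard Brownian motions. Then Assumption \ref{ass:Q}(b) holds. This finite-dimensional noise makes \eqref{eq:main} well-posed in every dimension for all stresses with $\beta>\frac23$, including \eqref{eq:well}.

\end{document}
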